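\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\RP}{\mathbb{RP}^1}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\iii}{\mathtt{i}}
\newcommand{\jjj}{\mathtt{j}}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\DeclareMathOperator{\dimh}{dim_H}
\DeclareMathOperator{\dima}{dim_A}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}

\begin{document}

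\title{The largest slices of the Takagi function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We give a formula for the Assouad dimension of the graph of the Takagi function $T_\lambda$, and for the maximal dimension of its slices, for every $\frac12<\lambda<1$. The Assouad and Hausdorff dimensions agree, so that Marstrand's bound holds for all slices, except along an infinite sequence of algebraic parameters decreasing to $\frac12$. At these parameters the dimension is given by the growth rate of exact overlaps, which we evaluate in infinitely many cases. The method also shows that the graph of the Weierstrass function with an integer base has equal Assouad and Hausdorff dimensions.
\end{abstract}

\maketitle

\section{Introduction}

For $\frac12<\lambda<1$, the \emph{Takagi function} is
\begin{equation*}
  T_\lambda(x)=\sum_{n=0}^\infty\lambda^n\dist(2^nx,\Z),\qquad x\in[0,1].
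\end{equation*}
We use the same symbol for a function on $[0,1]$ and for its graph, and all logarithms are to base $2$. A \emph{slice} of $T_\lambda$ is a set $T_\lambda\cap(V+x)$, where $x\in\R^2$ and $V$ belongs to the set $\RP$ of lines through the origin.

Following work of Ledrappier \cite{Ledrappier}, B\'ar\'any, Hochman, and Rapaport \cite{BHR} proved that the Hausdorff dimension of the graph is
\begin{equation*}
  \dimh(T_\lambda)=1+\log(2\lambda).
\end{equation*}
By Marstrand's slicing theorem \cite{Marstrand}, almost every slice in a given direction therefore has dimension at most $\log(2\lambda)$. For sets with arithmetic structure one hopes for such a bound on every slice. The model result is the solution of Furstenberg's intersection conjecture by Shmerkin \cite{Shmerkin} and Wu \cite{Wu2019}.

Anttila, B\'ar\'any, and K\"aenm\"aki \cite[Theorem 1.1]{ABK} related this problem to the Assouad dimension $\dima$ by proving that
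\begin{equation}\label{eq:abk}
  \max_{x\in T_\lambda,\,V\in\RP}\dimh(T_\lambda\cap(V+x))=\dima(T_\lambda)-1<1.
\end{equation}
They left open the value of this quantity, and whether it ever equals $\log(2\lambda)$. Fraser \cite[Question 17.11.1]{Fraser} had asked for the Assouad dimensions of the graphs of the Takagi and Weierstrass functions. Yu \cite{Yu} used roots of polynomials with coefficients $\pm1$ to find Takagi functions, in larger bases, whose Assouad dimension exceeds the Hausdorff dimension. Recently, Chrontsios-Garitsis \cite{CG} obtained upper bounds strictly below $2$ for the Takagi and Weierstrass functions in every integer base.

Our first result says that exact overlaps are the only source of exceptionally large slices. A \emph{piece of level $n$} is the part of $T_\lambda$ above a closed dyadic interval of length $2^{-n}$. Let $E_n(\lambda)$ be the largest number of pieces of level $n$ which are translates of each other and whose left endpoints lie on one line with slope in $[-K_\lambda,K_\lambda]$, where $K_\lambda=(2\lambda-1)^{-1}$. Such pieces overlap exactly when projected along the line. The \emph{overlap exponent} is
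\begin{equation*}
  \omega(\lambda)=\limsup_{n\to\infty}\frac{\log E_n(\lambda)}{n}.
\end{equation*}

\begin{theorem}\label{thm:main1}
  For every $\frac12<\lambda<1$,
  \begin{equation*}
    \max_{x\in T_\lambda,\,V\in\RP}\dimh(T_\lambda\cap(V+x))=\dima(T_\lambda)-1=\max\{\log(2\lambda),\omega(\lambda)\}.
  \end{equation*}
\end{theorem}

The overlap exponent can be studied by arithmetic means. This leads to our second result, which describes the exceptional set
\begin{equation*}
  \EE=\{\lambda\in(\tfrac12,1)\colon\dima(T_\lambda)\ne\dimh(T_\lambda)\}.
\end{equation*}

\begin{theorem}\label{thm:main2}
  The set $\EE$ is an infinite sequence decreasing to $\frac12$. Moreover:
  \begin{enumerate}
    \item If $\lambda\in\EE$, then $\lambda<2^{-4/5}=0.574\ldots$ and $2\lambda$ is an algebraic unit whose degree $d$ satisfies $(2\lambda)^{d+1}<2$.
    \item If $\ell\ge7$ is a prime and $2\lambda_\ell$ is the root of $z^\ell-2z^{(\ell+1)/2}+1$ in $(1,2)$, then $\lambda_\ell\in\EE$ and $\dima(T_{\lambda_\ell})=1+1/\ell$.
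  \end{enumerate}
\end{theorem}

Thus Marstrand's bound holds for every slice, and is attained, whenever $\lambda$ is rational, transcendental, or at least $2^{-4/5}$. For example, the largest slice of $T_{2/3}$ has dimension $\log\frac43=0.415\ldots$, whereas the explicit upper bound in \cite{ABK} is $0.996\ldots$. By \cite[Theorem 1.2]{ABK}, it also follows for $\lambda\notin\EE$ that all projections of the lift of Lebesgue measure to $T_\lambda$ have lower pointwise dimension at least one everywhere. We do not have a closed expression for $\omega(\lambda)$ at every parameter allowed by Theorem \ref{thm:main2}(1), only the bounds of Proposition \ref{prop:omega}. In particular, we locate the largest element of $\EE$ only between $\lambda_7\approx0.543$ and $2^{-4/5}$.

A large part of the proof applies to every function of the form
\begin{equation}\label{eq:W}
  W(x)=\sum_{n=0}^\infty\lambda^n\phi(b^nx),
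\end{equation}
where $b\ge2$ is an integer, $1/b<\lambda<1$, and $\phi$ is Lipschitz and $1$-periodic. The Hausdorff dimension of the graph was found by Shen \cite{Shen} for the Weierstrass function, where $\phi(x)=\cos(2\pi x)$, and by Ren and Shen \cite{RS} for all real analytic $\phi$. In this setting there are no exceptional parameters.

\begin{theorem}\label{thm:main3}
  If $\phi$ is real analytic and $W$ is not, then
  \begin{equation*}
    \dima(W)=\dimh(W)=2+\frac{\log\lambda}{\log b},
  \end{equation*}
  and every slice of $W$ has Assouad dimension at most $\dimh(W)-1$. In particular, this holds for the Weierstrass function for all integers $b\ge2$ and all $1/b<\lambda<1$.
\end{theorem}

The proofs start from an ergodic measure whose conditional measures live on the largest slices. If these slices are larger than Marstrand's bound, then the projected measures have dimension less than one. Entropy growth under convolution, in the manner of Hochman \cite{Hochman} and \cite{BHR,RS}, then shows that the lines obtained by magnifying a given slice carry almost no entropy. For algebraic $\lambda$ this forces exact overlaps. For transcendental $\lambda$ no exponential separation is available. The same difficulty was recently overcome for self-similar measures by OpenAI \cite{OpenAI} and by Kittle and Kogler \cite{KK}, in their proofs of the exact overlaps conjecture. Their theorem concerns independent digits, while the theorem of Jordan and Rapaport \cite{JR} on ergodic measures assumes exponential separation, so neither applies to our measure. We show instead that a fixed proportion of the entropy of a block of $n$ digits lies in one window of $n$ consecutive scales. This uses the fact, also central in \cite{KK}, that a sum of $k$ copies of a block takes only $k^{O(n)}$ values. The subsequent use of a single deep window is in the spirit of Wu \cite{Wu2025}.

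Section \ref{sec:prelim} collects notation and facts on entropy. Sections \ref{sec:measure} and \ref{sec:large} concern general functions of the form \eqref{eq:W}. Theorems \ref{thm:main1}, \ref{thm:main2}, and \ref{thm:main3} are proved in Sections \ref{sec:takagi}, \ref{sec:exceptional}, and \ref{sec:weierstrass}, respectively.

\section{Notation and preliminaries}\label{sec:prelim}

\subsection{Assouad dimension and magnifications}
The \emph{Assouad dimension} of $X\subset\R^2$ is the infimum of all $s$ for which there is $C$ such that, for all $0<r<R$, the intersection of $X$ with any ball of radius $R$ can be covered by $C(R/r)^s$ balls of radius $r$. It is never smaller than the Hausdorff dimension; see \cite{Fraser}.

Fix $W$ as in \eqref{eq:W} and write
\begin{equation*}
  \beta=b\lambda>1,\qquad\gamma=\beta^{-1},\qquad\chi=-\log\lambda.
\end{equation*}
Implicit constants may depend on $b$, $\lambda$, and $\phi$. Let $\Sigma_n=\{0,\ldots,b-1\}^n$. For $\iii=i_0\cdots i_{n-1}\in\Sigma_n$, put $x_\iii=\sum_{k<n}i_kb^{-k-1}$ and $I_\iii=[x_\iii,x_\iii+b^{-n}]$. A \emph{past} is a left-infinite word $p=\cdots p(2)p(1)$. The pasts form a compact space $\Sigma^-$, and $p\iii\in\Sigma^-$ denotes concatenation. For $x\in[0,1]$, let
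\begin{equation*}
  \psi_{p,k}(x)=b^{-k}(x+p(1)+p(2)b+\cdots+p(k)b^{k-1})
\end{equation*}
and
\begin{equation*}
  F_p(x)=W(x)-W(0)+\sum_{k=1}^\infty\lambda^{-k}\bigl(\phi(\psi_{p,k}(x))-\phi(\psi_{p,k}(0))\bigr).
\end{equation*}
These are the projections of the graph used in \cite{Ledrappier,RS}. The $k$th term of the series has Lipschitz constant $O(\gamma^k)$. Hence the functions $F_p-W$ are uniformly Lipschitz, $M=\sup_{p,x}|F_p(x)|$ is finite, and
\begin{equation}\label{eq:memory}
  \|F_p-F_q\|_\infty=O(\gamma^K)\quad\text{if $p(k)=q(k)$ for all $k\le K$.}
\end{equation}
For a digit $i$ we have $\psi_{p,k}((i+x)/b)=\psi_{pi,k+1}(x)$ and $W((i+x)/b)=\phi((i+x)/b)+\lambda W(x)$. By induction, this gives
\begin{equation}\label{eq:cocycle}
  F_p(x_\iii+b^{-n}x)=F_p(x_\iii)+\lambda^nF_{p\iii}(x)
\end{equation}
for all $\iii\in\Sigma_n$ and $x\in[0,1]$.

\subsection{Entropy at a scale}
We write $H(X\mid\GG)$ for the conditional Shannon entropy of a discrete random variable, and
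\begin{equation*}
  [X]_n=\lfloor\lambda^{-n}X\rfloor
\end{equation*}
for a real one. If $X$ can take at most $C$ values once $\GG$ and $X'$ are given, then $H(X\mid\GG)\le H(X'\mid\GG)+\log C$. We use this without comment. If $X$ takes at most $C'$ values in all, and at most $C$ values on an event $A$ once $\GG$ is given, then
\begin{equation}\label{eq:fano}
  H(X\mid\GG)\le1+\log C+\Prob(A^c)\log C'.
\end{equation}

For a bounded real random variable $X$ and $s\in\R$, we use the averaged entropy as in Varj\'u \cite{Varju}, and its increments:
\begin{equation*}
  H_s(X)=\int_0^1H(\lfloor2^sX+u\rfloor)\,du,\qquad v_s(X)=H_{s+1}(X)-H_s(X).
\end{equation*}
The same notation is used for the law of $X$. The quantities $H_s(X\mid\GG)$ and $v_s(X\mid\GG)$ are the averages over the conditional laws.

\begin{lemma}\label{lem:basic}
  The following statements hold for bounded real random variables.
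  \begin{enumerate}
    \item We have $H_s(X)=H(\lfloor2^{s'}X\rfloor)+O(1+|s-s'|)$, and $H_s(cX+y)=H_{s+\log c}(X)$ for $c>0$ and $y\in\R$. Moreover, $H_s(X)\to0$ as $s\to-\infty$, and $\sum_{s\in\Z}v_s(X)=H(X)$ if $X$ takes finitely many values.
    \item The quantity $v_s(X)$ lies in $[0,1]$ and is a concave function of the law of $X$. In particular, $v_s(X+X')\ge v_s(X)$ if $X$ and $X'$ are independent.
    \item If $X,X_1,\ldots,X_k$ are independent and the $X_i$ have the same law, then
    \begin{equation*}
      H_s(X+X_1+\cdots+X_k)-H_s(X)\le k(H_s(X+X_1)-H_s(X)).
    \end{equation*}
  \end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is immediate from the definition. Part (2) holds because $v_s(X)$ is the average over $u$ of $H(\lfloor2(2^sX+u)\rfloor\mid\lfloor2^sX+u\rfloor)$. Part (3) is the inequality of Kaimanovich and Vershik \cite{KV}. To see it, note that $H_s(X)-s$ is the differential entropy of $X+U$, where $U$ is uniform on $[0,2^{-s}]$ and independent of everything else. The increase caused by adding $X_j$ is thus the mutual information between $X_j$ and $X+U+X_1+\cdots+X_j$. By the data processing inequality, it is at most the mutual information between $X_j$ and $X+U+X_j$.
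\end{proof}

\subsection{Repeated convolutions}
The next lemma is a quantitative form of a step in Hochman's inverse theorem \cite{Hochman}. Its proof by conditional variances follows the idea of variance summation; see \cite{KK} and the references there. We need the following form of the Berry--Esseen theorem \cite{Goldstein}. If $G$ is the distribution function of a sum of independent bounded random variables $X_i$, with total variance $\varsigma^2>0$, and $\Phi$ is the normal distribution function with the same mean and variance, then
\begin{equation}\label{eq:BE}
  \|G-\Phi\|_{L^1(\R)}\le\varsigma^{-2}\sum_i\E|X_i-\E X_i|^3.
\end{equation}

\begin{lemma}\label{lem:amplify}
  There is an absolute constant $C_0$ with the following property. Let $X$ be bounded, let $Z$ be discrete, and suppose that $v_s(X\mid Z)\ge\eta>0$. If $X_1,\ldots,X_k$ are independent copies of $X$, then for every real $j\ge0$,
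  \begin{equation*}
    v_{s-j}(X_1+\cdots+X_k)\ge1-C_02^{-j}-C_02^j\eta^{-3}k^{-1/2}.
  \end{equation*}
\end{lemma}

\begin{proof}
For a law $\mu$ and $r=2^{-s-1}$, put $L(x)=\mu([x-r,x))$ and $R(x)=\mu([x,x+r))$. Then $v_s(\mu)$ is the average of the binary entropy of $L/(L+R)$ with respect to the probability density $(L+R)/(2r)$. For $q\le\frac12$, the binary entropy of $q$ lies between $2q$ and $2\sqrt q$. By Jensen's inequality,
\begin{equation}\label{eq:overlap}
  2m_s\le v_s(\mu)\le2\sqrt{m_s},\qquad\text{where }m_s=\frac1{2r}\int\min\{L,R\}\,dx.
\end{equation}

By scaling, assume that $s=0$. Let $J_x=[x-\frac12,x+\frac12)$ and $V(\mu)=\int\mu(J_x)\Var(\mu\mid J_x)\,dx$. In one of the two halves of $J_x$, every point is at least as far from the barycentre of $\mu|_{J_x}$ as from $x$. For every $\rho>0$, Chebyshev's inequality therefore gives
\begin{equation*}
  \min\{L(x),R(x)\}\le\mu([x-\rho,x+\rho])+\rho^{-2}\mu(J_x)\Var(\mu\mid J_x).
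\end{equation*}
Integrating, we get $m_0\le2\rho+\rho^{-2}V(\mu)$. The choice $\rho=m_0/4$ yields $V(\mu)\ge m_0^3/32\ge2^{-11}v_0(\mu)^6$. Hence the average $\bar V$ of $V$ over the conditional laws of $X$ given $Z$ is at least $2^{-11}\eta^6$.

Take independent copies $(X_i,Z_i)$ of $(X,Z)$ and independent uniform $u_i\in[0,1]$, and condition on all the triples $(Z_i,u_i,\lfloor X_i+u_i\rfloor)$. The $X_i$ remain independent and each is confined to an interval of length one, so the right-hand side of \eqref{eq:BE} is at most $1$. The conditional variance $\varsigma^2$ of their sum is itself a sum of $k$ independent variables in $[0,1]$ with mean $\bar V$. Thus $\varsigma^2\ge k\bar V/2$ outside an event of probability at most $\min\{1,4/(k\bar V)\}\le2(k\bar V)^{-1/2}$.

Apply \eqref{eq:overlap} with $r=2^{j-1}$ to the conditional law of the sum. Almost everywhere, $R(x)-L(x)=G(x+r)-2G(x)+G(x-r)$. Therefore
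\begin{equation*}
  1-2m_{-j}=\frac{\|R-L\|_{L^1}}{2r}\le\frac{4+r^2\|\Phi''\|_{L^1}}{2r}\le\frac2r+\frac r{2\varsigma}.
\end{equation*}
Averaging and using the concavity of $v_{-j}$ finishes the proof.
\end{proof}

\section{Slices and invariant measures}\label{sec:measure}

In this section we bound the Assouad dimension by a counting exponent, and realize the exponent as an entropy. Let
\begin{equation*}
  N_n=\max_{p\in\Sigma^-,\,y\in\R}\#\{\iii\in\Sigma_n\colon\dist(y,F_p(I_\iii))\le\lambda^n\}.
\end{equation*}
An interval of length $O(\lambda^n)$ meets $F_p(I_\iii)$ for $O(N_n)$ words $\iii\in\Sigma_n$. Let $\iii\in\Sigma_n$ and $\jjj\in\Sigma_m$. If $\iii\jjj$ is counted for $(p,y)$, then so is $\iii$, and by \eqref{eq:cocycle}, $\jjj$ is counted for $(p\iii,\lambda^{-n}(y-F_p(x_\iii)))$. Hence $N_{n+m}\le N_nN_m$, and the limit
\begin{equation*}
  \Delta=\lim_{n\to\infty}\frac{\log N_n}{n}
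\end{equation*}
exists. Since the $b^n$ numbers $F_p(x_\iii)$ lie in $[-M,M]$, the pigeonhole principle gives
\begin{equation}\label{eq:trivial}
  \Delta\ge\log\beta>0.
\end{equation}

\begin{proposition}\label{prop:upper}
  We have $\dima(W)\le1+\Delta/\log b$, and every slice of $W$ has Assouad dimension at most $\Delta/\log b$.
\end{proposition}

\begin{proof}
Fix a past $p$ and let $\jjj\in\Sigma_m$. Since $F_p-W$ is Lipschitz, \eqref{eq:cocycle} gives
\begin{equation}\label{eq:zoom}
  W(x_\jjj+b^{-m}x)=W(x_\jjj)+\lambda^m(F_{p\jjj}(x)+O(\gamma^m)).
\end{equation}
We cover the part of $W$ in a square $I_\jjj\times J$ by squares of side $b^{-m-n}$. Let $k\le n$ be the largest integer with $\lambda^k\ge\gamma^m$. For the points of the graph in the square, \eqref{eq:zoom} confines $F_{p\jjj}(x)$ to an interval of length $O(\lambda^k)$. These points therefore lie above $O(N_kb^{n-k})$ intervals of level $m+n$. Above each such interval they span a height $O(\min\{b^{-m},\lambda^{m+n}\})$, which is $O(b^{-m}\lambda^{n-k})$ by the choice of $k$. Hence $O(b^nN_k\beta^{n-k})$ squares suffice. By \eqref{eq:trivial}, this is at most $b^n2^{\Delta n+o(n)}$, uniformly in the square. The first claim follows.

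Now fix a non-vertical line and $n\in\N$. If $m$ is large, then for the points of the slice above $I_\jjj$, \eqref{eq:zoom} confines $F_{p\jjj}(x)$ to an interval of length $\lambda^n$. These points lie above at most $N_n$ subintervals of level $m+n$. Iterating, we see that the slice has Assouad dimension at most $\log N_n/(n\log b)$. Vertical slices contain at most one point.
\end{proof}

Let $\Omega=\{0,\ldots,b-1\}^\Z$, with coordinates $\xi_k$ and left shift $\sigma$. We write $\xi_{[j,k)}=\xi_j\cdots\xi_{k-1}$ and define continuous functions on $\Omega$ by
\begin{equation*}
  p_k=\cdots\xi_{k-2}\xi_{k-1},\qquad X_k=\sum_{l=0}^\infty\xi_{k+l}b^{-l-1},\qquad Y_k=F_{p_k}(X_k).
\end{equation*}
Let $\PP_k$ be the $\sigma$-algebra generated by $p_k$, and let $\FF_k$ be the one generated by $(p_k,Y_k)$. For $k\ge0$, \eqref{eq:cocycle} reads
\begin{equation}\label{eq:Y}
  Y_0=A_k+\lambda^kY_k,\qquad\text{where }A_k=F_{p_0}(x_{\xi_{[0,k)}})\text{ is $\PP_k$-measurable.}
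\end{equation}
Thus $\FF_k$ is generated by $\FF_0$ and $\xi_{[0,k)}$. In particular, $(\FF_k)_{k\in\Z}$ is increasing. For every probability measure on $\Omega$, the definition of $N_n$ and \eqref{eq:memory} give
\begin{equation}\label{eq:count}
  H(\xi_{[0,n)}\mid[Y_0]_n,\xi_{[-K,0)})\le\log N_n+O(1)\quad\text{whenever }\gamma^K\le\lambda^n.
\end{equation}

The following is a variational principle of the kind proved by Ledrappier and Walters \cite{LW}; see also Furstenberg \cite{Furstenberg}.

\begin{proposition}\label{prop:measure}
  There is an ergodic shift-invariant probability measure $\Prob$ on $\Omega$ with the following properties.
  \begin{enumerate}
    \item We have $H(\xi_{[0,n)}\mid\FF_0)=\Delta n$ for all $n$. Almost surely, the conditional probability of the observed word $\xi_{[0,n)}$ given $\FF_0$ is $2^{-\Delta n+o(n)}$.
    \item Let $e_n$ be the entropy of the conditional law of $[Y_0]_n$ given $\PP_0$, viewed as a random variable. Then $e_n/n\to a$ in $L^1$, where $a=H(\xi_0\mid\PP_0)-\Delta$.
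  \end{enumerate}
\end{proposition}

\begin{proof}
Choose $(p,y)$ attaining $N_n$. Let $\Prob_n$ be the law of the sequence for which $p_0=p$, the word $\xi_{[0,n)}$ is uniform among the $N_n$ words counted, and all later digits vanish. Let $\Prob$ be a weak accumulation point of $\frac1n\sum_{k<n}\sigma^k_*\Prob_n$. It is shift-invariant.

Under $\Prob_n$, both $p_k$ and $z_k=\lambda^{-k}(y-A_k)$ are functions of $\xi_{[0,k)}$, and $|z_k-Y_k|=O(\lambda^{n-k})$. Let $g(\,\cdot\mid q,z)$ be a strictly positive probability vector on the digits which depends continuously on $(q,z)\in\Sigma^-\times\R$. By the chain rule, Gibbs' inequality, and uniform continuity,
\begin{equation*}
  \log N_n\le\sum_{k<n}\int-\log g(\xi_k\mid p_k,z_k)\,d\Prob_n=\sum_{k<n}\int-\log g(\xi_k\mid p_k,Y_k)\,d\Prob_n+o(n).
\end{equation*}
Hence $\Delta\le\int-\log g(\xi_0\mid p_0,Y_0)\,d\Prob$. The infimum of the right-hand side over $g$ is $H(\xi_0\mid\FF_0)$: mix the true conditional probabilities with a small multiple of the uniform vector and approximate by continuous functions. So $H(\xi_0\mid\FF_0)\ge\Delta$. Invariant sets are $\PP_0$-measurable up to null sets, so this entropy is the average of the corresponding entropies of the ergodic components. Passing to a component, we may assume that $\Prob$ is ergodic.

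The conditional probability of $\xi_{[0,n)}$ given $\FF_0$ is the product over $k<n$ of the conditional probabilities of $\xi_k$ given $\FF_k$. Thus $H(\xi_{[0,n)}\mid\FF_0)=nH(\xi_0\mid\FF_0)$, and \eqref{eq:count} shows that $H(\xi_0\mid\FF_0)=\Delta$. The rest of (1) is the ergodic theorem.

Let $h=H(\xi_0\mid\PP_0)$, and let $h_n$ be the entropy of the conditional law of $\xi_{[0,n)}$ given $\PP_0$. The same product formula for $(\PP_k)$ and the $L^1$ ergodic theorem show that $h_n/n\to h$ in $L^1$. By the definition of $N_n$, we have $e_n\ge h_n-\log N_n$. On the other hand, $\PP_0$ and $\xi_{[0,n)}$ determine $[Y_0]_n$ up to $O(1)$ values, so
\begin{equation*}
  \E e_n=hn-H(\xi_{[0,n)}\mid\PP_0,[Y_0]_n)+O(1)\le(h-\Delta)n+O(1).
\end{equation*}
The two bounds together give (2).
\end{proof}

From now on, probabilities and entropies on $\Omega$ refer to this measure.

\section{Functions with large slices}\label{sec:large}

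We now study what happens when the inequality \eqref{eq:trivial} is strict. Let $\zeta_n$ be Borel maps on $\Sigma^-\times[-M,M]$ such that $\zeta_n$ takes at most $2^{O(n)}$ values. We say that $(\zeta_n)$ is \emph{determined by samples} if there is $k\in\N$ with the following property. Whenever $\iii_1,\ldots,\iii_k\in\Sigma_n$ and the points $x_{\iii_l}$ are pairwise at least $1/n$ apart, $\zeta_n$ takes at most $2^{o(n)}$ values on
\begin{equation}\label{eq:samples}
  \{(p,y)\colon|F_p(x_{\iii_l})-y|\le M\lambda^n\text{ for all }l\le k\},
\end{equation}
uniformly in the choice of the words. The goal of this section is the following result.

\begin{theorem}\label{thm:rigid}
  If $\Delta>\log\beta$ and $(\zeta_n)$ is determined by samples, then
  \begin{equation*}
    \sup_{j\ge0}H(\zeta_n(p_j,Y_j)\mid\FF_0)=o(n).
  \end{equation*}
\end{theorem}

We assume that $\Delta>\log\beta$ for the rest of the section. The constant of Proposition \ref{prop:measure}(2) then satisfies $a\le\log b-\Delta<\chi$. The first lemma is a version of Hochman's entropy growth theorem \cite{Hochman} which allows for the dependence between the digits.

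\begin{lemma}\label{lem:growth}
  For every $\eta>0$ there is $C_\eta>0$ such that the following holds for all large $r\in\N$ and all $K$ large in terms of $r$. If $\GG\subset\PP_0$ is a $\sigma$-algebra for which $\xi_{[-K,0)}$ is measurable, and $U$ is $\PP_0$-measurable with values in $[0,1]$, then
  \begin{equation*}
    H([U]_r\mid\GG)\le C_\eta\bigl(H([U+Y_0]_r\mid\GG)-ar\bigr)+\eta r.
  \end{equation*}
\end{lemma}

\begin{proof}
Put $\alpha=a/\chi<1$, $\kappa=(1-\alpha)/3$, $\eta'=\eta/(4\chi)$, and $R=\lceil\chi r\rceil$. Let $\mu$ and $\nu$ be the conditional laws of $Y_0$ and $U$ given $\GG$. All error terms below are uniform in $\GG$ and $U$.

By martingale convergence, for large $K$ we have
\begin{equation*}
  H([Y_0]_r\mid\xi_{[-K,0)})\le H([Y_0]_r\mid\PP_0)+r^{-2}.
\end{equation*}
This has two consequences. First,
\begin{equation}\label{eq:mu}
  \E H_R(\mu)=ar+o(r).
\end{equation}
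Second, the mutual information of $[U]_r$ and $[Y_0]_r$ given $\GG$ is at most $r^{-2}$. By Pinsker's inequality, the expected total variation distance between their conditional joint law and the product of its marginals is $O(1/r)$. Both variables take $2^{O(r)}$ values, so passing to the product changes the conditional entropy of their sum by $O(1)$. Thus
\begin{equation}\label{eq:indep}
  H([U+Y_0]_r\mid\GG)=\E H_R(\mu*\nu)+O(1).
\end{equation}

We next show that $\mu$ is far from uniform at most scales. For $q\in\N$ and integers $s\ge0$, let $w_s=\frac1q\sum_{i=s}^{s+q-1}v_i(\mu)$. Let $j=\lceil s/\chi\rceil$. Given $\PP_j\supset\GG$, the variable $Y_0$ is a translate of $\lambda^jY_j$. Concavity therefore gives
\begin{equation*}
  qw_s\ge\E(e_{\lceil q/\chi\rceil}\circ\sigma^j\mid\GG)-O(1).
\end{equation*}
By Proposition \ref{prop:measure}(2), $\E(\alpha-w_s)^+\le\delta_q$, where $\delta_q\to0$ as $q\to\infty$ and $\delta_q$ does not depend on $s$ or $\GG$. For fixed $q$, \eqref{eq:mu} gives $\sum_{s=0}^{R-1}\E w_s=\alpha R+o(R)$. Hence $\sum_{s=0}^{R-1}\E(w_s-\alpha)^+\le\delta_qR+o(R)$. Fix $q$ so large that $\delta_q\le\kappa\eta'$ and $C_02^{-q}\le\kappa/2$. Then
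\begin{equation}\label{eq:bad}
  \E\#\{0\le s<R\colon w_s>\alpha+\kappa\}\le\eta'R+o(R).
\end{equation}

Fix $k$ with $C_02^{2q}(\eta')^{-3}k^{-1/2}\le\kappa/2$. Let $S$ be the random set of integers $s\in[2q,R)$ with $v_s(\nu)\ge\eta'$ and $w_{s-2q}\le\alpha+\kappa$. If $s\in S$, then Lemmas \ref{lem:amplify} and \ref{lem:basic}(2) give $v_i(\mu*\nu^{*k})\ge1-\kappa$ for $s-2q\le i<s-q$. Therefore
\begin{equation*}
  \sum_{i=s-2q}^{s-q-1}\bigl(v_i(\mu*\nu^{*k})-v_i(\mu)\bigr)\ge\kappa q.
\end{equation*}
The summand is non-negative for every $i\in\Z$, and each $i$ occurs for at most $q$ values of $s$. Summing over $s\in S$ and using Lemma \ref{lem:basic}(3), we obtain
\begin{equation*}
  \kappa\#S\le H_R(\mu*\nu^{*k})-H_R(\mu)\le k(H_R(\mu*\nu)-H_R(\mu)).
\end{equation*}
Finally, $H_R(\nu)=\sum_{s=0}^{R-1}v_s(\nu)+O(1)$, so \eqref{eq:bad} gives $\E H_R(\nu)\le\E\#S+2\eta'R+o(R)$. In view of \eqref{eq:mu} and \eqref{eq:indep}, the lemma follows with $C_\eta=k/\kappa$.
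\end{proof}

The next lemma says that $\FF_0$ predicts a distant block $\xi_{[j,j+n)}$ almost as well as $\FF_j$ does.

\begin{lemma}\label{lem:predict}
  We have $\sup_{j\ge0}H(\xi_{[j,j+n)}\mid\FF_0)\le\Delta n+o(n)$.
\end{lemma}

\begin{proof}
Fix $\eta>0$. Take $r$ large, and then $K$ as in Lemma \ref{lem:growth} with $\gamma^K\le\lambda^r$. For $j\ge0$, let $U_j=\lambda^{-j}A_j-[A_j]_j\in[0,1)$, and let $\GG_j\subset\PP_j$ be generated by $\PP_0$, $[A_j]_j$, and $\xi_{[j-K,j)}$. By \eqref{eq:Y},
\begin{equation}\label{eq:split}
  \lambda^{-j}Y_0=[A_j]_j+U_j+Y_j.
\end{equation}
In particular, $[A_j]_j$ and $[Y_0]_j$ differ by $O(1)$, and so
\begin{equation*}
  \E e_{j+r}-\E e_j=H([Y_0]_{j+r}\mid\PP_0,[A_j]_j)+O(1)\ge H([U_j+Y_j]_r\mid\GG_j)-O(1).
\end{equation*}
The Ces\`aro averages in $j$ of the left-hand side tend to $ar$. By Lemma \ref{lem:growth}, shifted by $j$, the Ces\`aro averages of $H([U_j]_r\mid\GG_j)$ have upper limit at most $\eta r+O(C_\eta)$.

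Let $c_j=H(\xi_{[j,j+r)}\mid\FF_0,\xi_{[j-K,j)})$. By \eqref{eq:split}, $Y_0$ determines $[A_j]_j$ up to $O(1)$ values, and these two together with $[U_j]_r$ determine $[Y_j]_r$ up to $O(1)$ values. Hence \eqref{eq:count} gives
\begin{equation*}
  c_j\le H([U_j]_r\mid\GG_j)+\log N_r+O(1).
\end{equation*}
By stationarity, $c_j=H(\xi_{[0,r)}\mid\FF_{-j},\xi_{[-K,0)})$, which is non-decreasing in $j$. The bound on the averages therefore holds for every term: if $r$ is large enough, then $c_j\le(\Delta+3\eta)r$ for all $j\ge0$. Split $\xi_{[j,j+n)}$ into its first $K$ digits, blocks of length $r$, and a remainder. The chain rule gives
\begin{equation*}
  H(\xi_{[j,j+n)}\mid\FF_0)\le(\Delta+3\eta)n+(K+r)\log b.
\end{equation*}
As $\eta$ was arbitrary, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Let $k$ be as in \eqref{eq:samples}, fix $j\ge0$, and put $Z=\zeta_n(p_j,Y_j)$. Take $k$ conditionally independent copies of $\xi_j\xi_{j+1}\cdots$ given $\FF_j$, and let $\iii_1,\ldots,\iii_k$ be their initial words of length $n$. Since $Z$ is $\FF_j$-measurable and $\FF_0\subset\FF_j$,
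\begin{align*}
  H(Z\mid\FF_0)-H(Z\mid\FF_0,\iii_1,\ldots,\iii_k)&\le H(\iii_1,\ldots,\iii_k\mid\FF_0)-H(\iii_1,\ldots,\iii_k\mid\FF_j)\\
  &\le k\bigl(H(\xi_{[j,j+n)}\mid\FF_0)-\Delta n\bigr).
\end{align*}
By Lemma \ref{lem:predict}, this is $o(n)$ uniformly in $j$.

By \eqref{eq:cocycle}, the pair $(p_j,Y_j)$ almost surely lies in the set \eqref{eq:samples}. By Proposition \ref{prop:measure}(1) and \eqref{eq:trivial}, the conditional law of $X_j$ given $\FF_j$ has no atoms. Hence the points $x_{\iii_l}$ are pairwise at least $1/n$ apart with probability tending to one. By stationarity, this probability does not depend on $j$. Now \eqref{eq:fano} gives $H(Z\mid\iii_1,\ldots,\iii_k)=o(n)$ uniformly in $j$, and the theorem follows.
\end{proof}

\section{Assouad dimension of the Takagi function}\label{sec:takagi}

In this section and the next, $b=2$ and $\phi(x)=\dist(x,\Z)$, so that $W=T_\lambda$ and $\beta=2\lambda$. We deduce Theorem \ref{thm:main1} from the following statement.

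\begin{proposition}\label{prop:takagi}
  If $\Delta>\log\beta$, then $\lambda$ is algebraic and $\Delta\le\omega(\lambda)$.
\end{proposition}

On $\psi_{p,k}([0,1])$ the function $\phi$ is affine with slope $(-1)^{p(k)}$. Hence $F_p=f_{t(p)}$, where
\begin{equation*}
  f_t(x)=T_\lambda(x)+tx,\qquad t(p)=\sum_{k=1}^\infty(-1)^{p(k)}\gamma^k.
\end{equation*}
Since $\gamma>\frac12$, the numbers $t(p)$ fill the interval $[-K_\lambda,K_\lambda]$. For $\iii\in\Sigma_n$ we have
\begin{equation}\label{eq:theta}
  t(p\iii)=\gamma^nt(p)+\theta_\iii,\qquad\text{where }\theta_\iii=\gamma^n\sum_{k=0}^{n-1}(-1)^{i_k}\beta^k.
\end{equation}
By \eqref{eq:cocycle} with $t(p)=0$, the pieces above $I_\iii$ and $I_\jjj$, where $\iii,\jjj\in\Sigma_n$, are translates of each other if and only if $\theta_\iii=\theta_\jjj$. Consequently,
\begin{equation}\label{eq:En}
  E_n(\lambda)=\max_{|t|\le K_\lambda,\ y,\theta\in\R}\#\{\iii\in\Sigma_n\colon f_t(x_\iii)=y\text{ and }\theta_\iii=\theta\}.
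\end{equation}
In this section we write $t_j=t(p_j)$.

\begin{proof}[Proof of Theorem \ref{thm:main1}]
The conditional law of $X_0$ given $\FF_0$ is carried by $\{x\colon T_\lambda(x)=Y_0-t_0x\}$. By Proposition \ref{prop:measure}(1) and the mass distribution principle, this set almost surely has Hausdorff dimension at least $\Delta$. By Proposition \ref{prop:upper}, the maximal dimension of a slice is thus $\Delta$, and by \eqref{eq:abk} it equals $\dima(T_\lambda)-1$. Since $E_n(\lambda)\le N_n$ by \eqref{eq:En}, we have $\Delta\ge\max\{\log\beta,\omega(\lambda)\}$. Proposition \ref{prop:takagi} gives the reverse inequality.
\end{proof}

The transcendental case of Proposition \ref{prop:takagi} rests on the next lemma, which is proved in Subsection \ref{subsec:window}. The scale $\rho$ in it may be arbitrarily small in terms of $n$.

\begin{lemma}\label{lem:window}
  For every $\delta>0$ there is $c>0$ such that the following holds for all large $n$. If $\iii$ is a random word in $\Sigma_n$ and $Z$ is a discrete random variable with $H(\theta_\iii\mid Z)\ge\delta n$, then there is $\rho>0$ such that
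  \begin{equation*}
    H\bigl(\lfloor\theta_\iii/(\rho\gamma^n)\rfloor\bigm|\lfloor\theta_\iii/\rho\rfloor,Z\bigr)\ge cn.
  \end{equation*}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:takagi}]
Two points determine a line. More precisely, on the set \eqref{eq:samples} with $k=2$, both $t(p)$ and $y$ range over intervals of length $O(n\lambda^n)$. So the maps $\zeta_n(p,y)=([t(p)]_n,[y]_n)$ are determined by samples, and Theorem \ref{thm:rigid} gives
\begin{equation}\label{eq:Dn}
  D_n:=\sup_{j\ge0}H([t_j]_n,[Y_j]_n\mid\FF_0)=o(n).
\end{equation}

\emph{The algebraic case.} Suppose that $\lambda$ is algebraic. By Liouville's inequality, there is $C\in\N$ with $\lambda^C\le\frac14$ and the following property for all $n\ge1$. If $P$ is an integer polynomial of degree at most $n$, with coefficients of modulus at most $4^n$, and $|P(\lambda)|\le2\cdot4^n\lambda^{Cn}$, then $P(\lambda)=0$. By \eqref{eq:Dn},
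\begin{equation}\label{eq:alg}
  H(\xi_{[0,n)}\mid\FF_0,[t_n]_{Cn},[Y_n]_{Cn})\ge\Delta n-o(n).
\end{equation}
Fix the values of the conditioning variables, and let $\Lambda\subset\Sigma_n$ be the set of words compatible with them. By \eqref{eq:theta} and \eqref{eq:Y}, each of $\theta_\iii$ and $f_{t_0}(x_\iii)$ varies by at most $\lambda^{Cn}$ over $\iii\in\Lambda$.

Applying the property of $C$ to $\beta^n(\theta_\iii-\theta_\jjj)$ shows that $\theta_\iii$ is constant on $\Lambda$. Next, take three points $(x_l,y_l)$ of the form $(x_\iii,T_\lambda(x_\iii))$ with $\iii\in\Lambda$, and consider
\begin{equation*}
  4^n\bigl((x_2-x_1)(y_3-y_1)-(x_3-x_1)(y_2-y_1)\bigr).
\end{equation*}
Since $y_l=\sum_{k<n}\lambda^k\dist(2^kx_l,\Z)$, this is an integer polynomial in $\lambda$ of the permitted size. Its value does not change when $y_l$ is replaced by $y_l+t_0x_l$, so its modulus is at most $2\cdot4^n\lambda^{Cn}$. It therefore vanishes, and the points $(x_\iii,T_\lambda(x_\iii))$, $\iii\in\Lambda$, are collinear.

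If $\#\Lambda\ge2$, then the slope of their line is within $2^n\lambda^{Cn}\le2^{-n}$ of $-t_0$. Hence $\#\Lambda\le E_n(\lambda)$ whenever $|t_0|\le K_\lambda-2^{-n}$. The probability of this event tends to one. Indeed, $|t_0|=K_\lambda$ only for constant pasts, and these have probability zero because $\Prob$ is ergodic with positive entropy. Now \eqref{eq:fano} and \eqref{eq:alg} give $\log E_n(\lambda)\ge\Delta n-o(n)$, so $\Delta\le\omega(\lambda)$.

\emph{The transcendental case.} Suppose that $\lambda$ is transcendental. We derive a contradiction by showing that $t_j$ carries too much entropy for \eqref{eq:Dn}. Fix a large $n$ and put
\begin{equation*}
  \iii_l=\xi_{[ln,(l+1)n)},\qquad Z_l=([t_{ln}]_n,[Y_{ln}]_n).
\end{equation*}
The variable $Z_0$ is $\FF_0$-measurable and determines the function $f_{t_0}-Y_0$ up to an error $O(\lambda^n)$. Hence
\begin{equation}\label{eq:block}
  \Delta n\le H(\iii_0\mid Z_0)\le\log N_n+O(1)=\Delta n+o(n).
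\end{equation}
By transcendence, $\iii\mapsto\theta_\iii$ is injective on $\Sigma_n$. Lemma \ref{lem:window} with $\delta=\Delta$ thus provides $\rho>0$ such that the coarse and fine values
\begin{equation*}
  B_l=\lfloor\theta_{\iii_l}/\rho\rfloor,\qquad B_l'=\lfloor\theta_{\iii_l}/(\rho\gamma^n)\rfloor
\end{equation*}
satisfy $H(B_l'\mid B_l,Z_l)\ge cn$ for all $l$. Here $c>0$ does not depend on $n$.

Let $m\in\N$. Let $\HH$ be generated by $\FF_0$ and all $(B_l,Z_l)$ with $0\le l<m$, and let $\HH_l$ be generated by $\HH$ and $\iii_{l+1},\ldots,\iii_{m-1}$. We claim that conditioning on $\HH_l$ removes little of the entropy of $B_l'$. By the chain rule and \eqref{eq:Dn},
\begin{align*}
  \sum_{l<m}H(\iii_l\mid\HH_l)=H(\xi_{[0,mn)}\mid\HH)&\ge\Delta mn-H((B_l,Z_l)_{l<m}\mid\FF_0)\\
  &\ge m\bigl(\Delta n-D_n-H(B_0\mid Z_0)\bigr).
\end{align*}
Also, $H(\iii_l\mid B_l,Z_l)=H(\iii_0\mid Z_0)-H(B_0\mid Z_0)$. Since $B_l'$ is a function of $\iii_l$, the data processing inequality gives
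\begin{align*}
  \sum_{l<m}\bigl(H(B_l'\mid B_l,Z_l)-H(B_l'\mid\HH_l)\bigr)&\le\sum_{l<m}\bigl(H(\iii_l\mid B_l,Z_l)-H(\iii_l\mid\HH_l)\bigr)\\
  &\le m\bigl(H(\iii_0\mid Z_0)-\Delta n+D_n\bigr).
\end{align*}
By \eqref{eq:Dn} and \eqref{eq:block}, if $n$ is large enough, then for all $m$,
\begin{equation}\label{eq:fine}
  \sum_{l<m}H(B_l'\mid\HH_l)\ge\tfrac12cmn.
\end{equation}

By \eqref{eq:theta},
\begin{equation*}
  t_{mn}=\gamma^{mn}t_0+\sum_{l<m}\gamma^{(m-1-l)n}\theta_{\iii_l}.
\end{equation*}
Put $\rho_l=\rho\gamma^{(m-l)n}$ and $Q_l=\lfloor t_{mn}/\rho_l\rfloor$ for $0\le l\le m$. Given $\HH_l$, we know $t_0$ and the terms with index greater than $l$ exactly. We know the term with index $l$ up to $\rho_{l+1}$, and the sum of the earlier terms up to $O(\rho_l)$. Thus, given $\HH_l$, the variable $Q_{l+1}$ takes $O(1)$ values, and $Q_l$ determines $B_l'$ up to $O(1)$ values. Since $Q_l$ determines $Q_{l+1}$ up to two values,
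\begin{equation*}
  H(Q_l\mid\HH)-H(Q_{l+1}\mid\HH)\ge H(Q_l\mid Q_{l+1},\HH_l)-1\ge H(B_l'\mid\HH_l)-O(1).
\end{equation*}
The implicit constant is independent of $n$, $m$, and $\rho$. Summing over $l$ and using \eqref{eq:fine}, we find that for one fixed large $n$,
\begin{equation*}
  H(Q_0\mid\FF_0)\ge H(Q_0\mid\HH)\ge\tfrac14cmn\quad\text{for all }m.
\end{equation*}
Choose $C\in\N$ with $\lambda^C<\gamma$. For large $m$ we have $\lambda^{Cmn}\le\rho\gamma^{mn}$, so $H(Q_0\mid\FF_0)\le D_{Cmn}+1=o(m)$. This is the desired contradiction.
\end{proof}

\subsection{Proof of Lemma \ref{lem:window}}\label{subsec:window}
Write $v_s=v_s(\theta_\iii\mid Z)$, so that $\sum_{s\in\Z}v_s=H(\theta_\iii\mid Z)\ge\delta n$. Let $m=\lfloor n\log\beta\rfloor$, and for $0<\eta\le\frac12$ consider the finite set $S_\eta=\{s\in\Z\colon v_s\ge\eta\}$. We claim that there is an absolute constant $C_1$ such that
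\begin{equation}\label{eq:sumset}
  \#(S_\eta+J)\le C_1n\log(\#J/\eta)
\end{equation}
for every non-empty $J\subset\{0,\ldots,m-1\}$.

Fix $j_0\in\N$ with $C_02^{-j_0}\le\frac14$, and let $k=\lceil(2^{j_0+3}C_0)^2\eta^{-6}\rceil$. Let $\Theta_u$, $u\in J$, be independent, each being a sum of $k$ independent copies of $\theta_\iii$. By Lemma \ref{lem:amplify}, $v_{s-j}(\Theta_u)\ge\frac12$ for all $s\in S_\eta$ and $j\in[j_0,j_0+1]$. Since $0<\log\beta<1$, for each $u\in J$ there is an integer $l_u\in[0,n]$ with $u\le l_u\log\beta<u+1$. Put
\begin{equation*}
  \Xi=\sum_{u\in J}\gamma^{l_u}\Theta_u.
\end{equation*}
For $s\in S_\eta$ and $u\in J$, Lemma \ref{lem:basic} gives
\begin{equation*}
  v_{s+u-j_0}(\Xi)\ge v_{s+u-j_0-l_u\log\beta}(\Theta_u)\ge\tfrac12.
\end{equation*}
Hence $H(\Xi)\ge\frac12\#(S_\eta+J)$. On the other hand, $\Xi$ is a combination of $\gamma,\ldots,\gamma^{2n}$ with integer coefficients of modulus at most $k\#J$. So $H(\Xi)\le2n\log(2k\#J+1)$, and \eqref{eq:sumset} follows.

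Taking $J=\{0\}$, we obtain
\begin{equation*}
  \sum_{s\in\Z}\min\{v_s,\eta\}=\int_0^\eta\#S_x\,dx\le C_1n\int_0^\eta\log(1/x)\,dx.
\end{equation*}
Fix $\eta=\eta(\delta)$ so small that the right-hand side is at most $\delta n/2$, and write $S=S_\eta$. Since $v_s\le1$, we have $\#S\ge\delta n/2$. Fix also an integer $\ell=\ell(\delta)$ with $\ell\delta/4>C_1\log(\ell/\eta)$.

Suppose that every set of $m$ consecutive integers contains at most $m/\ell$ elements of $S$. Choose $u_1,\ldots,u_\ell$ independently and uniformly from $\{0,\ldots,m-1\}$. For $i\ne i'$, the expected size of $(S+u_i)\cap(S+u_{i'})$ is at most $\#S/\ell$. Therefore
\begin{equation*}
  \E\#\bigcup_{i=1}^\ell(S+u_i)\ge\ell\#S-\binom\ell2\frac{\#S}{\ell}\ge\frac{\ell\delta n}{4},
\end{equation*}
which contradicts \eqref{eq:sumset}. Hence some interval $[s_0,s_0+m)$ with $s_0\in\Z$ contains more than $m/\ell$ elements of $S$, and so
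\begin{equation*}
  H_{s_0+m}(\theta_\iii\mid Z)-H_{s_0}(\theta_\iii\mid Z)\ge\eta m/\ell.
\end{equation*}
By Lemma \ref{lem:basic}(1), the assertion holds for large $n$ with $\rho=2^{-s_0}$ and $c=\eta\log\beta/(2\ell)$.\qed

\section{Exceptional parameters}\label{sec:exceptional}

By Theorem \ref{thm:main1}, we have $\lambda\in\EE$ if and only if $\omega(\lambda)>\log\beta$. If $\beta$ is not a root of a non-zero polynomial with coefficients in $\{-1,0,1\}$, then $\iii\mapsto\theta_\iii$ is injective on each $\Sigma_n$, and $\omega(\lambda)=0$.

Suppose from now on that $\beta$ is such a root. Then $\beta$ is an algebraic unit whose conjugates have modulus less than $2$. Since $1<\beta<2$, its degree $d$ is at least $2$. The map $z\mapsto\beta z+1$ permutes the finite ring $\Z[\beta]/2\Z[\beta]$. Let $L$ be the period of $0$ under this map, so that
\begin{equation}\label{eq:L}
  1+\beta+\cdots+\beta^{n-1}\in2\Z[\beta]\quad\text{if and only if}\quad L\mid n.
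\end{equation}
Modulo $2$, the minimal polynomial of $\beta$ divides $1+z+\cdots+z^{L-1}$. Thus $L\ge d+1\ge3$.

\begin{proposition}\label{prop:omega}
  We have $\omega(\lambda)\le1/L\le1/(d+1)$. If $\beta$ is a root of a polynomial of degree $\ell-1$ all of whose coefficients are $\pm1$, then $\omega(\lambda)\ge1/\ell$, with equality if $\ell$ is prime or the polynomial is irreducible.
\end{proposition}

The lower bound is the construction of Yu \cite{Yu}, which we include for base $2$.

\begin{proof}
Let $\Lambda\subset\Sigma_n$ be a set with at least two elements on which $\theta_\iii$ and $f_t(x_\iii)$ are constant, as in \eqref{eq:En}. For $\iii\in\Lambda$, define $\tau_0(\iii)=t$ and $\tau_{k+1}(\iii)=\gamma(\tau_k(\iii)+(-1)^{i_k})$. Since $f_t(\frac12)=(1+t)/2$, \eqref{eq:cocycle} gives
\begin{equation}\label{eq:expansion}
  2f_t(x_\iii)=\sum_{k<n}\lambda^ki_k(1+\tau_k(\iii))=\sum_{k<n}\lambda^ki_k(2+\beta\tau_{k+1}(\iii)).
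\end{equation}
Let $\mathcal R$ be the ring of quotients of elements of $\Z[\beta]$ by odd integers. Note that $\gamma\in\Z[\beta]$ and $2\mathcal R\cap\Z[\beta]=2\Z[\beta]$.

Call $m\in\{1,\ldots,n\}$ a \emph{merging time} if $m-1$ is the last index at which some two words $\iii,\jjj\in\Lambda$ differ. Consider such $m$, $\iii$, and $\jjj$. We have $\tau_n(\iii)=\tau_n(\jjj)$ because $\theta_\iii=\theta_\jjj$. Running the recursion backwards gives $\tau_k(\iii)=\tau_k(\jjj)$ for all $k\ge m$. Let $\tau$ be the common value at $k=m$. The terms with $k\ge m$ in \eqref{eq:expansion} agree for the two words, and hence so do the sums over $k<m$.

For $k<m$ we have $\tau_{k+1}(\iii)\in\beta^{m-1-k}\tau+\Z[\beta]$, and $\tau_m(\iii)=\tau$ exactly. Since $\lambda^{-1}=2\gamma$, it follows that
\begin{equation*}
  \lambda^{1-m}\sum_{k<m}\lambda^ki_k(2+\beta\tau_{k+1}(\iii))\in\beta\tau\sum_{k<m}2^{m-1-k}i_k+2\Z[\beta],
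\end{equation*}
and likewise for $\jjj$. The integer $\sum_{k<m}2^{m-1-k}(i_k-j_k)$ is odd. Subtracting the two relations therefore gives $\tau\in2\mathcal R$.

In particular, $t\in\mathcal R$. Since $1\equiv-1$ modulo $2$, the class of $\tau_k(\iii)$ in $\mathcal R/2\mathcal R$ does not depend on $\iii$, and we have shown that it vanishes at every merging time. If $m<m'$ are merging times, then the backward recursion gives
\begin{equation*}
  0\equiv\tau_m\equiv\beta^{m'-m}\tau_{m'}+\sum_{k<m'-m}\beta^k\equiv\sum_{k<m'-m}\beta^k\pmod{2\mathcal R}.
\end{equation*}
By \eqref{eq:L}, $L$ divides $m'-m$. So there are at most $\lceil n/L\rceil$ merging times. A word in $\Lambda$ is determined by its digits $i_{m-1}$ at the merging times $m$. Hence $\#\Lambda\le2^{\lceil n/L\rceil}$, which proves the upper bound.

For the lower bound, the hypothesis provides $\iii\in\Sigma_\ell$ with $\theta_\iii=0$. Let $\jjj$ be obtained from $\iii$ by changing every digit. Then $\theta_\jjj=0$ and $1-x_\jjj=x_\iii+2^{-\ell}$. By the symmetry of $T_\lambda$ and \eqref{eq:cocycle},
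\begin{equation*}
  T_\lambda(x_\jjj)=T_\lambda(x_\iii+2^{-\ell})=T_\lambda(x_\iii)+\lambda^\ell T_\lambda(1)=T_\lambda(x_\iii).
\end{equation*}
By \eqref{eq:cocycle} again, the $2^k$ concatenations of $k$ words from $\{\iii,\jjj\}$ are all counted in \eqref{eq:En} with $t=\theta=0$ and the same $y$. Thus $\omega(\lambda)\ge1/\ell$. Finally, reducing the polynomial modulo $2$ shows that $L\mid\ell$. As $L\ge d+1\ge3$, we get $L=\ell$ if $\ell$ is prime or $d=\ell-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
Let $\lambda\in\EE$. Then $\log\beta<\omega(\lambda)\le1/L$, so $\beta^{d+1}\le\beta^L<2$. If $\lambda\ge\frac12+\varepsilon$, this bounds $d$ in terms of $\varepsilon$. There are only finitely many algebraic integers of bounded degree whose conjugates have modulus less than $2$. Hence $\EE\cap[\frac12+\varepsilon,1)$ is finite for every $\varepsilon>0$.

To finish (1), it suffices to show that $L\ge5$. The smallest quadratic unit greater than $1$ is the golden ratio, which exceeds $2^{1/3}$, so $d\ge3$. Suppose that $L=4$. Then $d=3$, and the minimal polynomial $P$ of $\beta$ is congruent to $1+z+z^2+z^3$ modulo $2$. Thus $P(1)$ is a non-zero even integer. But $|P(1)|\le9(\beta-1)<9(2^{1/4}-1)<2$, a contradiction.

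For (2), write $\ell=2k+1$ and
\begin{equation*}
  P(z)=\frac{z^\ell-2z^{k+1}+1}{z-1}=z^{2k}+\cdots+z^{k+1}-z^k-\cdots-1.
\end{equation*}
By Descartes' rule of signs, $P$ has exactly one positive root. We have $P(1)=-1$. At $z=2^{1/\ell}$ the numerator equals $3-2^{1+(k+1)/\ell}\ge3-2^{11/7}>0$. Hence $1<2\lambda_\ell<2^{1/\ell}$. By Proposition \ref{prop:omega}, $\omega(\lambda_\ell)=1/\ell>\log(2\lambda_\ell)$, and Theorem \ref{thm:main1} gives (2). Since $\lambda_\ell\to\frac12$, the set $\EE$ is infinite.
\end{proof}

\section{Assouad dimension of the Weierstrass function}\label{sec:weierstrass}

Let $W$ be as in \eqref{eq:W}, with $\phi$ real analytic and $W$ not real analytic. Ren and Shen \cite[Main Theorem and Theorem A]{RS} proved that $\dimh(W)=2+\log\lambda/\log b$ and that their condition (H) holds. In our notation, this condition says that
\begin{equation}\label{eq:H}
  F_p-F_q\text{ is non-constant whenever }p\ne q.
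\end{equation}
By \cite[Corollary 1.1]{RS}, the function $\phi(x)=\cos(2\pi x)$ is covered for all $b$ and $\lambda$. We use \eqref{eq:H} to show that finitely many points of a level set of $F_p$ reveal the last digits of $p$.

\begin{lemma}\label{lem:analytic}
  There is $\kappa>0$ such that the maps $\zeta_n(p,y)=p(\lfloor\kappa n\rfloor)\cdots p(1)$ are determined by samples.
\end{lemma}

\begin{proof}
Consider the functions $g=F_p-F_q$ with $p(1)\ne q(1)$. The series defining $F_p-W$ converges uniformly in $p$ on a complex neighbourhood of $[0,1]$. So these functions are real analytic and form a compact subset of $C^l([0,1])$ for every $l$. By \eqref{eq:H} and compactness, there are $Q\in\N$ and $c>0$ such that $\max_{1\le l\le Q}|g^{(l)}(x)|\ge2c$ for all such $g$ and all $x\in[0,1]$. Hence there is $N\in\N$ such that, for each $g$ and each subinterval of length $1/N$, some derivative of order $l\in\{1,\ldots,Q\}$ has modulus at least $c$ on the whole subinterval.

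Let $k=NQ+1$, and take $k$ points of $[0,1]$ which are pairwise at least $\rho$ apart. Some $Q+1$ of them lie in one interval of length $1/N$. For the corresponding order $l$, the divided difference of $g$ at $l+1$ of these points has modulus at least $c/l!$, by the mean value theorem. It is also at most $(l+1)\rho^{-l}$ times the oscillation of $g$ on the points. So the oscillation of $g$ on the $k$ points is at least $c'\rho^Q$, where $c'=c/(Q+1)!$.

Now let $(p,y)$ and $(q,y')$ lie in the set \eqref{eq:samples}, with $p\ne q$. Write $p=p'\jjj$ and $q=q'\jjj$, where $\jjj\in\Sigma_m$, $m\ge0$, and $p'(1)\ne q'(1)$. With $g=F_{p'}-F_{q'}$, \eqref{eq:cocycle} gives
\begin{equation*}
  g(x_\jjj+b^{-m}x)=g(x_\jjj)+\lambda^m(F_p(x)-F_q(x)).
\end{equation*}
The oscillation of $F_p-F_q$ on the points $x_{\iii_l}$ is at most $4M\lambda^n$. Therefore $c'(b^{-m}/n)^Q\le4M\lambda^n$. For large $n$ this forces $m\ge\kappa n$, where $\kappa=\chi/(2Q\log b)$. Thus $\zeta_n$ is constant on the set \eqref{eq:samples}.
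\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main3}]
Suppose that $\Delta>\log\beta$. Apply Theorem \ref{thm:rigid} to the maps of Lemma \ref{lem:analytic} with $j=\lfloor\kappa n\rfloor$. It gives $H(\xi_{[0,j)}\mid\FF_0)=o(j)$, whereas this entropy equals $\Delta j$ by Proposition \ref{prop:measure}(1). Hence $\Delta=\log\beta$. Proposition \ref{prop:upper} now gives the bound for the slices, as well as
\begin{equation*}
  \dimh(W)\le\dima(W)\le1+\frac{\log\beta}{\log b}=2+\frac{\log\lambda}{\log b}=\dimh(W).\qedhere
\end{equation*}
\end{proof}

\end{document}
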